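# Type isomorphism with sums is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two simple types built from atoms, unit, products, sums and function types are isomorphic if and only if they are equal as arithmetic expressions over the positive integers. Type isomorphism with sums is therefore decidable, and every identity of Tarski's high school algebra problem holds in every cartesian closed category with binary coproducts. The proof finds the isomorphism by Lovász cancellation in a category with finite hom-sets. It then turns it into a λ-term using Ilik's continuation-passing Kripke models with polymorphic answer type. We also show that the analogous statement for dependent types is false, and that it is undecidable whether a given term with sums is invertible.

## 1. Introduction

Consider the simply typed λ-calculus with types

$$A,B ::= X_1\mid\dots\mid X_n\mid 1\mid A\times B\mid A+B\mid A\to B$$

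and full βη-equality, including the η-law for sums. This is the free cartesian closed category with binary coproducts. Write $A\cong B$ if there are closed terms of types $A\to B$ and $B\to A$ that are mutually inverse up to βη.

The *value* $|A|$ of a type is the function of $x_1,\dots,x_n$ obtained by reading $X_i$ as $x_i$, reading $1,+,\times$ arithmetically, and putting $|A\to B|=|B|^{|A|}$. Counting elements in finite sets shows that isomorphic types have equal values on the positive integers. The converse, and the decidability of $\cong$, have been open; see [10, 14, 15].

### Previous results

Tarski's *high school identities* (HSI) are the laws of commutative semirings without zero, together with

$$1^x=1,\quad x^1=x,\quad x^{y+z}=x^yx^z,\quad (xy)^z=x^zy^z,\quad (x^y)^z=x^{yz}.$$

All of them are type isomorphisms.

- Without sums, isomorphism coincides with equality of values and is decidable (Soloviev [21]; Bruce, Di Cosmo and Longo [7]).
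- Equality of values is decidable (Macintyre [18]). It is not axiomatised by HSI (Wilkie [23]) or by any finite set of identities (Gurevič [11]). Wilkie obtained a complete system by adding symbols for positive polynomials such as $1-x+x^2$, but these do not denote types.
- Fiore, Di Cosmo and Balat [10] showed that the Wilkie–Gurevič identities are isomorphisms, so $\cong$ has no finite equational axiomatisation. They also showed that the correspondence with arithmetic fails when the empty type is added.
- Ilik [14] proved decidability for a subclass of types on which HSI is complete, and for arbitrary types after the atoms are instantiated by finite types.
- Alsulami, Jackson and Kinyon [1] recently proved that all true identities hold in multiplicatively idempotent HSI algebras, including Brouwerian lattices. Thus types with equal values are logically equivalent.
- Altenkirch [2] lists the completeness of finite sets for definable isomorphism, for dependent types built from $1,2,\Sigma,\Pi$, as the open "semantic half" of his University Algebra conjecture.

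### New results

**Theorem 1.** *For types $A$ and $B$ the following are equivalent.*

- *(a) $A\cong B$.*
- *(b) $|A|$ and $|B|$ agree on the positive integers.*
- *(c) $A=B$ is derivable from HSI and the rule "from $P\times C=Q\times C$ infer $P=Q$".*

*Hence type isomorphism is decidable, and an isomorphism can be computed when one exists.*

The main new implication is (b)⇒(a). The implication (b)⇒(c) is a variant of Wilkie's completeness theorem. The following is immediate.

**Corollary 2.** *Every identity of $(\mathbb N_{>0},1,+,\times,\uparrow)$ holds up to isomorphism in every cartesian closed category with binary coproducts. For types, each of $A\times C\cong B\times C$, $A+C\cong B+C$ and $(C\to A)\cong(C\to B)$ implies $A\cong B$.*

With an empty type $0$, weak excluded middle is the only obstruction to the correspondence. Put $\neg A=A\to0$ and $W=\prod_i(\neg X_i+\neg\neg X_i)$.

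**Theorem 3.** *In the calculus with $0$, two types $A,B$ have equal values on the nonnegative integers (with $0^0=1$) if and only if $W\times A\cong W\times B$.*

We also prove two negative results.

**Theorem 4.** *In dependent type theory with a type variable, $1$, $2$ (with large elimination), $\Sigma$ and $\Pi$, there are two types that have equal cardinality in every finite-set interpretation but are not definably isomorphic.*

So the semantic half of Altenkirch's conjecture, as described in [2], holds for simple types and fails for dependent types.

**Theorem 5.** *It is undecidable whether a given closed simply typed term with sums is invertible. This holds with one atom and without the empty type.*

The classical syntactic approach to type isomorphism first characterises the invertible terms [8, 7, 2]. Theorem 5 shows that with sums no decidable characterisation exists.

We do not settle the decidability of $\cong$ in the presence of $0$, and we claim no useful complexity bound.

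### Method

Section 3 reduces the problem to cancelling a factor from $A\times C\cong B\times C$. Lovász's counting argument [17] does this in categories with finite hom-sets, which the λ-calculus does not have. Section 4 therefore builds a category of *local maps* with finite hom-sets. A local map is a natural transformation between finite tables of observations.

Section 5 turns local maps into terms. It uses the key idea of Ilik's continuation-passing models [13]: a computation runs over a growing context and is polymorphic in its answer type. Such a computation can split on a sum and pass the outcome to the metalanguage, whatever the type of the term under construction. We use this to fill in whole tables of observations. We also remember the results of earlier splits, an idea related to [3, 5, 6].

## 2. Conventions and quoted results

Fix $n\ge1$. A *model* is a tuple $S=(S_1,\dots,S_n)$ of sets, possibly empty. It gives the usual interpretation $[\![-]\!]$ of types and terms.

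Values are positive real-analytic functions on $\Omega=(0,\infty)^n$. From now on, $|A|=|B|$ means equality on $\Omega$.

The proof of Theorem 1 uses three published results.

**Set completeness** (Dougherty and Subrahmanyam [9]; also Scherer [20]). Two terms that have the same interpretation in every model are βη-equal.

**Ax's theorem** [4, Theorem 3]. Let $F$ be a field of characteristic zero with derivations $\partial_1,\dots,\partial_n$ and common constant field $C$. Let $y_j\in F$ and $z_j\in F^\times$, for $1\le j\le r$, satisfy $\partial_i z_j=z_j\partial_i y_j$. If the $y_j$ are $\mathbb Q$-linearly independent modulo $C$, then

$$\operatorname{trdeg}_C C(y_1,\dots,y_r,z_1,\dots,z_r)\ge r+\operatorname{rank}(\partial_i y_j).$$

We apply this to the fraction field of the real-analytic functions on $\Omega$, where $C=\mathbb R$.

**O-minimality** (Wilkie [22]). A subset of $\mathbb R$ definable with parameters in the real exponential field is a finite union of points and intervals.

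It follows that a definable analytic function on $(0,\infty)$ that vanishes on the positive integers is zero. Applying this one variable at a time, condition (b) of Theorem 1 is equivalent to $|A|=|B|$.

## 3. Reduction to cancellation

### 3.1 Wilkie's generators

The construction and independence lemma in this subsection are due to Wilkie [23]. We include a short proof from Ax's theorem.

Let $T_0=\{x_1,\dots,x_n\}$. Suppose $T_h$ is a family of positive functions that is algebraically independent over $\mathbb R$. Define:

- $M_h$, the multiplicative monoid generated by $T_h$;
- $\mathcal P_h$, the set of irreducible elements of $\mathbb Z[T_h]$ that are positive on $\Omega$ and do not belong to $T_h\setminus T_0$;
- $T_{h+1}$, the family consisting of $T_0$ and the functions $p^m$, indexed by $(p,m)\in\mathcal P_h\times(M_h\setminus\{1\})$.

The set $\mathcal P_h$ contains the $x_i$, and its constant members are the prime numbers. Irreducibles stay irreducible when indeterminates are adjoined, so inductively $T_h\subseteq T_{h+1}$.

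**Lemma 6.** *The family $T_{h+1}$ is algebraically independent over $\mathbb R$.*

*Proof.* Let $\Lambda$ be the family of functions $\log q$, for nonconstant $q\in\mathcal P_h$. We show that $T_j\cup\Lambda$ is algebraically independent, first for $j=h$ and then for $j=h+1$.

Let $Y_j$ consist of $\Lambda$ and the functions $\log t$ for $t\in T_j\setminus T_0$. It suffices to show that $Y_j$ is $\mathbb Q$-linearly independent modulo $\mathbb R$. To see this, note that by descending through the stages, any finite part of $T_j\cup\Lambda$ can be enlarged to a finite $T'\cup\Lambda'$ such that:

- $x_i\in T'$ and $\log x_i\in\Lambda'$ for all $i$;
- if $\log q\in\Lambda'$, then $q\in\mathbb Z[T']$;
- if $p^m\in T'\setminus T_0$, then $m\in\mathbb Z[T']$ and $\log p\in\Lambda'\cup\mathbb R$.

The corresponding $r=\#\Lambda'+\#T'-n$ members of $Y_j$ lie in $\mathbb R(T',\Lambda')$, as do their exponentials. Their Jacobian has rank $n$. By Ax's theorem this field has transcendence degree at least $\#\Lambda'+\#T'$, so its generators are independent.

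*Case $j=h$.* An integer relation modulo $\mathbb R$ exponentiates to $\prod q^{a_q}\prod t^{b_t}=c$ with $c$ constant. Since $T_h$ is independent over $\mathbb R$, the constant $c$ is rational. The $q$ and $t$ are pairwise non-associate nonconstant irreducibles of $\mathbb Z[T_h]$, so all exponents vanish.

*Case $j=h+1$.* A relation has the form

$$\sum_q a_q\log q+\sum_{p,m}b_{p,m}\,m\log p=c,\qquad m\in M_h\setminus\{1\}.$$

By the first case, this is a polynomial identity in the independent family $T_h\cup\Lambda$. The coefficient of $\log q$ gives $a_q=0$. For nonconstant $p$, the coefficient of $m\log p$ gives $b_{p,m}=0$. The coefficient of $m$ gives $\sum_{p\text{ prime}}b_{p,m}\log p=0$, so the remaining $b_{p,m}$ vanish. ∎

Let $T,M,\mathcal P$ be the unions over all $h$. Let $E\subseteq M$ be the monoid generated by $T\setminus T_0$. We obtain two facts.

**(W1)** $M$ is the free commutative monoid on $T$, and its elements are linearly independent. Each is uniquely the product of a monomial in the $x_i$ and an element of $E$.

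**(W2)** The functions $p^m$, for $(p,m)\in\mathcal P\times M$, list the positive irreducibles of $\mathbb Z[T]$ without repetition. Every positive $f\in\mathbb Z[T]$ factors uniquely as $\prod(p^m)^{v_{p,m}}$. For $k\in M$ we then have $f^k=\prod(p^{mk})^{v_{p,m}}$, which lies in $E$ if $k\ne1$.

For (W2), note that a factor of a positive function has no zeros, so it has constant sign on the connected set $\Omega$.

### 3.2 Reduced types

Call a type *reduced* if every subexpression $K\to P$ has $|K|\in M\setminus\{1\}$. By induction and (W2), reduced types have values in $\mathbb Z[T]$, and reduced arrow types have values in $E$.

A *monomial* is a possibly empty product of atoms and reduced arrow types. Its value lies in $M$. Multiplying out the sums and products that are not under an arrow writes a reduced type $A$ as a nonempty sum of monomials. This uses only the semiring laws. The factors of each resulting monomial are pairwise disjoint subexpressions of $A$.

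**Lemma 7.** *Every type is HSI-equal to a reduced type.*

*Proof.* First, a type with value $1$ at $(2,\dots,2)$ is HSI-equal to $1$. It cannot be an atom or a sum. If it is a product, both factors have value $1$ there, and if it is an arrow, its codomain does. So the claim follows by induction.

Now prove the lemma by induction on the type. The only nontrivial case is $K\to P$ with $K,P$ reduced. Write $K$ as a sum of monomials $K_j$, so that $K\to P$ equals $\prod_j(K_j\to P)$. Whenever $|K_j|=1$, replace that factor by $P$. ∎

Let $N_0$ consist of the types built from $1$ by $\times$. Let $N_{d+1}$ be generated from the atoms and $1$ by $+$, $\times$ and the operations $K\to(-)$, where $K\in N_d$ and $|K|\in M\setminus\{1\}$. We call these $K$ the *exponents* of $N_{d+1}$; they are closed under products. The classes $N_d$ increase, and their union is the class of reduced types.

Call an equivalence relation $\sim$ on $N_{d+1}$ *admissible* if the following hold, where $K,L$ range over exponents.

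- **(A1)** It is compatible with $+$, $\times$ and each $K\to(-)$, and it satisfies the semiring laws.
- **(A2)** $(K\to1)\sim1$, $\ (K\to P\times Q)\sim(K\to P)\times(K\to Q)$, and $(K\to(L\to P))\sim(K\times L\to P)$.
- **(A3)** If $|K|=|L|$, then $(K\to P)\sim(L\to P)$.
- **(A4)** If $P\times C\sim Q\times C$, then $P\sim Q$.

**Proposition 8.** *If $\sim$ is admissible and $A,B\in N_{d+1}$ satisfy $|A|=|B|$, then $A\sim B$.*

*Proof.* Define *depth* to be $0$ on atoms and $1$, the maximum on sums and products, and $1+\operatorname{depth}(P)$ on $K\to P$. We use induction on a bound $h$ for the depths of $A$ and $B$.

Write both types as sums of monomials. By (W1), the monomials can be paired so that paired monomials have equal values and the same atomic factors. It remains to prove $U\sim V$ for types

$$U=\prod_i(K_i\to P_i),\qquad V=\prod_j(L_j\to Q_j)$$

of depth at most $h$ with $|U|=|V|$. We use an inner induction on the total length of the $P_i$ and $Q_j$. If both products are empty, there is nothing to prove.

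Otherwise choose $K$ among the $K_i,L_j$ so that $k=|K|$ is minimal for divisibility in $M$. Let $P$ be the product of the $P_i$ with $|K_i|=k$, and let $Q$ be the product of the $Q_j$ with $|L_j|=k$. Let $U_0,V_0$ be the products of the remaining factors. By (A2) and (A3),

$$U\sim(K\to P)\times U_0,\qquad V\sim(K\to Q)\times V_0.$$

For $p\in\mathcal P$, the multiplicity of $p^k$ in $|U|$ equals that of $p$ in $|P|$. This follows from (W2), because $m|K_i|=k$ forces $|K_i|=k$ and $m=1$. The same holds for $V$ and $Q$. So every $p\in\mathcal P$ has the same multiplicity in $|P|$ and $|Q|$, and therefore

$$|P|\,e=|Q|\,e'\quad\text{for some }e,e'\in E.$$

Expand $P$ and $Q$ into monomials. By (W1), there are monomials $u$ of $P$ and $v$ of $Q$ with $|u|e=|v|e'$, and they have the same atomic factors. Delete those factors to obtain $u',v'$. Then $|u'|e=|v'|e'$, so $|P||v'|=|Q||u'|$. These types have depth less than $h$, so the outer induction gives

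$$P\times v'\sim Q\times u'.\tag{1}$$

Let $U_1$ be the product of $U_0$ and the types $K\times K'\to P'$, where $K'\to P'$ runs over the factors of $u'$. By (A2), $U_1\sim(K\to u')\times U_0$. Define $V_1$ in the same way from $v'$ and $V_0$. Apply $K\to(-)$ to (1) and multiply by $U_0\times V_0$. This gives

$$U\times V_1\sim V\times U_1.$$

The same calculation holds for values, so $|U_1|=|V_1|$.

The new codomains $P'$ are disjoint proper subexpressions of the codomains that were removed, and at least one codomain was removed. So the total length has decreased and the depth has not increased. The inner induction gives $U_1\sim V_1$. Hence $U\times V_1\sim V\times V_1$, and (A4) gives $U\sim V$. ∎

## 4. Local maps

An *index category for $N_d$* is a category $\mathcal C$ whose objects are the types in $N_d$, together with a closed term of type $I\to J$ for each morphism $\rho:I\to J$. We write $\rho$ also for this term and for its interpretations. We require:

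- **(I1)** The hom-sets of $\mathcal C$ are finite.
- **(I2)** The object $1$ is terminal. The object $I\times K$ is a product with projections $\pi,\pi'$, and $\pi$ is an epimorphism.
- **(I3)** In every model, interpretation is a functor $\mathcal C\to\mathbf{Set}$ that sends $\pi,\pi'$ to the set-theoretic projections.
- **(I4)** Types with equal values are isomorphic in $\mathcal C$.

**Proposition 9.** *Every $N_d$ has an index category.*

For $N_0$, take exactly one morphism between any two objects. For the induction step, fix an index category $\mathcal C$ for $N_d$. In this section and the next we construct an index category $\mathcal L$ for $N_{d+1}$.

### 4.1 Tables

For $A\in N_{d+1}$, $I\in\mathcal C$ and a model $S$, define the set of *tables* $A[I,S]$ by

$$
\begin{aligned}
X_i[I,S]&=S_i, & (P\times Q)[I,S]&=P[I,S]\times Q[I,S],\\
1[I,S]&=\{*\}, & (P+Q)[I,S]&=P[I,S]\sqcup Q[I,S],\\
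&& (K\to P)[I,S]&=P[I,S]^{\mathcal C(I,K)}.
\end{aligned}
$$

A table lists the values of a function at the finitely many arguments that $\mathcal C$ can compute from one element of $I$.

A morphism $\rho:I\to J$ induces $\rho_*:A[I,S]\to A[J,S]$. It is the identity on atoms and $1$, and acts componentwise on products and sums. On arrows it is given by

$$(\rho_*f)(\sigma)=\rho_*(f(\sigma\rho)),\qquad \sigma\in\mathcal C(J,K).$$

A tuple of maps $g:S\to S'$ induces a map $g_*$ that relabels the atomic entries, which we call *leaves*. The two actions are functorial and commute. So $A[-,-]$ is a functor $\mathcal C\times\mathbf{Set}^n\to\mathbf{Set}$.

The *shape* $\operatorname{sh}a$ of a table $a$ is its image in the model where every $S_i$ is a singleton. For fixed $A$ and $I$ there are finitely many shapes. The tables of a given shape are exactly the labellings of its finitely many leaves. Each is a relabelling of the *generic* table of that shape, in which every leaf is labelled by itself.

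A *local map* $A\to B$ is a natural transformation $A[-,-]\to B[-,-]$. Let $\mathcal L$ be the category with objects $N_{d+1}$ and local maps as morphisms.

Every model embeds in one whose sets are all nonempty, and embeddings induce injections on tables. This gives:

**(N)** Two families of maps between sets of tables, natural in $S$, are equal if they agree whenever all $S_i$ are nonempty.

**Lemma 10.** *The category $\mathcal L$ satisfies (I1) and (I2).*

*Proof.* The terminal object and products are computed pointwise. If all $S_i$ are nonempty, then every $B[I,S]$ is nonempty, so the projection $(A\times B)[I,S]\to A[I,S]$ is surjective. By (N), the projection is an epimorphism. This proves (I2).

For (I1), define finite sets of objects of $\mathcal C$ by

$$
\begin{gathered}
\Delta(X_i)=\Delta(1)=\{1\},\\
\Delta(P\times Q)=\Delta(P+Q)=\Delta(P)\cup\Delta(Q)\cup\{1\},\\
\Delta(K\to P)=\{J\times K:J\in\Delta(P)\}.
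\end{gathered}
$$

We claim that $b\in B[I,S]$ is determined by the tables $\rho_*b$, for $J\in\Delta(B)$ and $\rho:I\to J$. Use induction on $B$. The map $I\to1$ detects atomic entries and the summand of a sum, so only the arrow case needs comment. For $\sigma:I\to K$ and $\rho:I\to J$ with $J\in\Delta(P)$, we have

$$\rho_*(b(\sigma))=\pi_*\big((\langle\rho,\sigma\rangle_*b)(\pi')\big).$$

By induction these tables determine $b(\sigma)$, which proves the claim.

By naturality, a local map $A\to B$ is thus determined by its components at the objects $J\in\Delta(B)$. Each such component is determined by its values on the finitely many generic tables. Each of these values lies in a finite set. ∎

### 4.2 Cancellation

**Lemma 11** (Lovász [17]). *In a category with finite products and finite hom-sets, suppose that $A\times C\cong B\times C$ and that there is a morphism $1\to C$. Then $A\cong B$.*

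*Proof.* Let $\mathcal D$ be the full subcategory on $A$ and $B$. For an object $Y$, let $h_Y$ be the finite presheaf $\operatorname{Hom}(-,Y)$ on $\mathcal D$. Then $h_A\times h_C\cong h_B\times h_C$, and every presheaf has a map to $h_C$. So every finite presheaf $F$ has equally many maps to $h_A$ and to $h_B$.

Classifying maps by their kernels gives

$$\#\operatorname{Hom}(F,G)=\sum_\theta\#\operatorname{Inj}(F/\theta,G),$$

where $\theta$ runs over the congruences of $F$. By induction on the size of $F$, it has equally many injections into $h_A$ and into $h_B$. Taking $F=h_A$ and $F=h_B$ gives injections in both directions. By finiteness $h_A\cong h_B$, and Yoneda's lemma gives $A\cong B$. ∎

**Lemma 12.** *Isomorphism in $\mathcal L$ is admissible. Hence $\mathcal L$ satisfies (I4).*

*Proof.* The operations in (A1) are functorial on local maps, and the semiring laws hold by the usual natural bijections of sets. The same is true of (A2), using $\mathcal C(I,K\times L)\cong\mathcal C(I,K)\times\mathcal C(I,L)$. Condition (A3) follows from (I4) for $\mathcal C$.

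For (A4), suppose $A\times C\cong B\times C$ in $\mathcal L$. The object $C$ may have no global element, so we add parameters and then remove them.

Put $Z=X_1\times\dots\times X_n$. Let $\mathcal L_Z$ have the same objects as $\mathcal L$, with

$$\mathcal L_Z(P,Q)=\mathcal L(Z\times P,Q)$$

and composition that shares the parameter in $Z$. This category has finite hom-sets and the same finite products as $\mathcal L$. By induction on $C$ there is a local map $Z\to C$: use the left summand at sums and constant tables at arrows. So Lemma 11 applies in $\mathcal L_Z$. It gives mutually inverse maps

$$\varphi_z:A[I,S]\to B[I,S],\qquad \psi_z:B[I,S]\to A[I,S],\qquad z\in S_1\times\dots\times S_n,$$

natural in $I$ and in $(S,z)$.

Fix $I$. The singleton model gives a bijection $s\mapsto s'$ between shapes. By naturality, $\varphi_z$ maps the tables of shape $s$ bijectively onto those of shape $s'$.

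Apply $\varphi$ to the generic table of shape $s$, using $n$ fresh labels for $z$. By naturality the result is a recipe valid for all $S$ and $z$: each leaf of $s'$ receives either the label of a fixed leaf of $s$, or a component $z_i$. The second alternative contradicts surjectivity when every $S_i$ has two elements.

So the recipes do not mention $z$. They define maps $A[I,S]\to B[I,S]$ for all models $S$, natural in $S$. The same holds for $\psi$. By (N), these maps are natural in $I$ and mutually inverse. This proves (A4), and Proposition 8 gives (I4). ∎

## 5. From local maps to terms

It remains to attach terms to local maps and to prove (I3) for $\mathcal L$.

### 5.1 Observations

Fix a model $S$. For $I\in\mathcal C$ and $c\in[\![I]\!]$, define $\operatorname{obs}_c:[\![A]\!]\to A[I,S]$. It is the identity on atoms and $1$, acts componentwise on products and sums, and is given on arrows by

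$$\operatorname{obs}_c(f)(\sigma)=\operatorname{obs}_c\big(f(\sigma(c))\big).$$

**Lemma 13.**

- *(a) $\rho_*\operatorname{obs}_c(x)=\operatorname{obs}_{\rho(c)}(x)$.*
- *(b) An element $x\in[\![A]\!]$ is determined by its observations at all $I$ and $c$.*

*Proof.* Both parts are by induction on $A$. For (a) at an arrow, both sides send $\sigma$ to $\operatorname{obs}_{\rho(c)}(x(\sigma(\rho(c))))$. The other cases are immediate.

For (b), the observation at $I=1$ detects atomic entries and the summand of a sum. At an arrow $K\to P$, for $b\in[\![K]\!]$, part (a) gives

$$\operatorname{obs}_c(x(b))=\pi_*\big(\operatorname{obs}_{(c,b)}(x)(\pi')\big).$$

So the observations of $x$ determine those of each $x(b)$. ∎

For each local map $\varphi:A\to B$ we will construct a closed term $t_\varphi$ such that, in every model and for all $I,c,x$,

$$\operatorname{obs}_c([\![t_\varphi]\!](x))=\varphi(\operatorname{obs}_c(x)).\tag{2}$$

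The difficulty is that a term must be well typed in all its branches, including branches that no input reaches. Repeating a test creates such branches, and there may be no term to put in them. We avoid this by remembering earlier tests.

### 5.2 Computations with polymorphic answer type

Let $\operatorname{Tm}(\Gamma,C)$ be the set of terms of type $C$ in context $\Gamma$. Contexts are ordered by extension. Let $F$ be a family of sets $F(\Gamma)$ that grows with $\Gamma$.

A *continuation* over $\Gamma$ with answer type $C$ is a family of maps

$$\kappa_{\Gamma'}:F(\Gamma')\to\operatorname{Tm}(\Gamma',C),\qquad\Gamma'\supseteq\Gamma.$$

A *computation* $m$ of an element of $F$ over $\Gamma$ assigns a term $m\kappa\in\operatorname{Tm}(\Gamma,C)$ to every type $C$ and every such $\kappa$. This is the forcing relation of Ilik's universal model [13]. We omit its outer quantifier over extensions of $\Gamma$, since our operations are defined in every context.

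We use return, sequencing, and splitting of a term $e:P_1+P_2$:

$$
\begin{aligned}
\mathsf{ret}(v)\,\kappa&=\kappa(v),\\
(v\leftarrow m;\ m'(v))\,\kappa&=m\,(v\mapsto m'(v)\,\kappa),\\
\mathsf{split}(e)\,\kappa&=\mathsf{case}\ e\ \mathsf{of}\ \big(y_1.\,\kappa(1,y_1)\ \|\ y_2.\,\kappa(2,y_2)\big).
\end{aligned}
$$

Here $y_1,y_2$ are fresh variables determined by the context.

Let $\gamma$ be an environment for $\Gamma$ in some model. Let $v\in F(\Gamma')$, and let $\gamma'$ be an environment for $\Gamma'$ extending $\gamma$. Say that $m$ *reaches $(v,\gamma')$ from $\gamma$* if

$$[\![m\kappa]\!]\gamma=[\![\kappa_{\Gamma'}(v)]\!]\gamma'\quad\text{for all answer types and all }\kappa.$$

Three rules follow directly from the definitions.

- $\mathsf{ret}(v)$ reaches $(v,\gamma)$.
- If $[\![e]\!]\gamma=\operatorname{in}_j a$, then $\mathsf{split}(e)$ reaches $((j,y_j),\gamma[y_j\mapsto a])$.
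- If $m$ reaches $(v,\gamma')$ from $\gamma$, and $m'(v)$ reaches $(v',\gamma'')$ from $\gamma'$, then their sequence reaches $(v',\gamma'')$ from $\gamma$.

### 5.3 Reflection

A *record* is a table of terms that also stores the functions it tabulates. Define $\operatorname{Rec}_A(\Gamma,I)$ by

$$\operatorname{Rec}_{X_i}=\operatorname{Tm}(\Gamma,X_i),\qquad
\operatorname{Rec}_{K\to P}=\operatorname{Tm}(\Gamma,K\to P)\times\operatorname{Rec}_P^{\,\mathcal C(I,K)},$$

with a singleton, a product and a disjoint union for $1$, $\times$ and $+$.

Erasing the stored functions from a record $\xi$ gives a table $\bar\xi\in A[I,\operatorname{Tm}_\Gamma]$, where $\operatorname{Tm}_\Gamma$ is the model $(\operatorname{Tm}(\Gamma,X_i))_i$. Put $\operatorname{sh}\xi=\operatorname{sh}\bar\xi$.

For $x\in[\![A]\!]$ and $c\in[\![I]\!]$, define "$\xi$ *describes* $x$ at $(\gamma,c)$" by induction on $A$.

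- At an atom, it means $[\![\xi]\!]\gamma=x$. At $1$ it always holds.
- At a product, it holds componentwise.
- At a sum, $\xi$ and $x$ lie in the same summand and it holds there.
- At an arrow, $(f,r)$ describes $x$ if $[\![f]\!]\gamma=x$ and each $r(\sigma)$ describes $x(\sigma(c))$.

This relation persists when $\gamma$ is extended. It implies

$$\gamma_*\bar\xi=\operatorname{obs}_c(x),\tag{3}$$

where $\gamma_*$ relabels each leaf by evaluating it at $\gamma$.

**Lemma 14.** *Let $u\in\operatorname{Tm}(\Gamma,I)$, and write $c=[\![u]\!]\gamma$.*

*(a) For $e\in\operatorname{Tm}(\Gamma,A)$ there is a computation $\mathsf{reflect}_A(e,u)$ of a record at $I$. From every $\gamma$, it reaches some $(\xi,\gamma')$ such that $\xi$ describes $[\![e]\!]\gamma$ at $(\gamma',c)$.*

*(b) Let $\pi:I\to J$ be an epimorphism of $\mathcal C$, and let $\xi\in\operatorname{Rec}_A(\Gamma,J)$. There is a computation $\mathsf{extend}_A(\xi,u)$ of an element of the family*

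$$\Gamma'\mapsto\{\xi'\in\operatorname{Rec}_A(\Gamma',I):\pi_*\operatorname{sh}\xi'=\operatorname{sh}\xi\}.$$

*If $\xi$ describes $x$ at $(\gamma,\pi(c))$, then from $\gamma$ it reaches some $(\xi',\gamma')$ such that $\xi'$ describes $x$ at $(\gamma',c)$.*

The shape condition in (b) is part of the family. It therefore holds in every branch, whether or not that branch is reached.

*Proof.* (a) Use induction on $A$. At an atom return $e$, and at $1$ return $*$. At a product, reflect the two projections in turn. At a sum, use

$$(j,y)\leftarrow\mathsf{split}(e);\quad \xi\leftarrow\mathsf{reflect}(y,u);\quad \mathsf{ret}(\operatorname{in}_j\xi).$$

At $K\to P$, run through the finite set $\mathcal C(I,K)$, performing

$$r(\sigma)\leftarrow\mathsf{reflect}_P(e(\sigma u),u),$$

and return $(e,r)$. In each case the assertion follows from the three rules of §5.2 and persistence.

(b) Again use induction on $A$. At an atom or $1$, return $\xi$. At a product, extend the components in turn. At a sum, $\xi=\operatorname{in}_j\xi_0$; extend $\xi_0$ and apply $\operatorname{in}_j$. No new split is made.

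At $K\to P$, let $\xi=(f,r)$. For each $\sigma\in\mathcal C(I,K)$ in turn, perform

$$r'(\sigma)\leftarrow
\begin{cases}
\mathsf{extend}_P(r(\tau),u)&\text{if }\sigma=\tau\pi\text{ for some }\tau\in\mathcal C(J,K),\\
\mathsf{reflect}_P(f(\sigma u),u)&\text{otherwise.}
\end{cases}$$

Then return $(f,r')$. The morphism $\tau$ is unique because $\pi$ is an epimorphism. So for every $\tau$ we have $\pi_*\operatorname{sh}r'(\tau\pi)=\operatorname{sh}r(\tau)$, which is the shape condition.

Suppose $\xi$ describes $x$ at $(\gamma,\pi(c))$. In the first case, $r(\tau)$ describes $x(\tau(\pi(c)))=x(\sigma(c))$, and the induction hypothesis applies. In the second case, $[\![f(\sigma u)]\!]\gamma=x(\sigma(c))$, and part (a) applies. So the record reached describes $x$. ∎

### 5.4 Reification

Fix $A$, and let $s$ be a shape of $A$ at $I$. A *germ over $(I,s)$ into $B$* is a family of maps

$$\psi_\rho:\{a\in A[J,S]:\rho_*\operatorname{sh}a=s\}\to B[J,S],\qquad\rho:J\to I,$$

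that is natural in $S$ and satisfies

$$\tau_*\psi_{\rho\tau}(a)=\psi_\rho(\tau_*a)\qquad\text{for }\tau:J'\to J.\tag{4}$$

A local map $A\to B$ restricts to a germ over every $(I,s)$.

**Lemma 15.** *Let $\psi$ be a germ over $(I,s)$ into $B$. Let $u\in\operatorname{Tm}(\Gamma,I)$, and let $\xi\in\operatorname{Rec}_A(\Gamma,I)$ have shape $s$. There is a term $t=\mathsf{reify}_B(\psi,u,\xi)\in\operatorname{Tm}(\Gamma,B)$ with the following property.*

*Suppose $\xi$ describes $x$ at $(\gamma,[\![u]\!]\gamma)$. Then for all $\rho:J\to I$ and $c\in[\![J]\!]$ with $\rho(c)=[\![u]\!]\gamma$,*

$$\operatorname{obs}_c([\![t]\!]\gamma)=\psi_\rho(\operatorname{obs}_c x).$$

*Proof.* Put $a=\operatorname{obs}_c x$. By Lemma 13(a) and (3), $\rho_*a=\gamma_*\bar\xi$. This has shape $s$, so $\psi_\rho(a)$ is defined. We use induction on $B$.

*Atom.* Take $t=\psi_{\mathrm{id}}(\bar\xi)$, computed in the model $\operatorname{Tm}_\Gamma$. Naturality in $S$ and (4) give

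$$[\![t]\!]\gamma=\psi_{\mathrm{id}}(\gamma_*\bar\xi)=\psi_{\mathrm{id}}(\rho_*a)=\rho_*\psi_\rho(a)=\psi_\rho(a).$$

*Unit and product.* Take the unit term, or the pair of the terms for the two components of $\psi$.

*Sum.* Let $a'$ be any table in the domain of any $\psi_{\rho'}$. By (4) and naturality in $S$,

$$\operatorname{sh}\big(\rho'_*\psi_{\rho'}(a')\big)=\psi_{\mathrm{id}}(s).$$

Both $\rho'_*$ and $\operatorname{sh}$ preserve summands. So all values of $\psi$ lie in a single summand, and $\psi=\operatorname{in}_j\circ\psi'$ for a germ $\psi'$. Take $t=\operatorname{in}_j\mathsf{reify}(\psi',u,\xi)$.

*Arrow $B=K\to P$.* Let $\pi,\pi'$ be the projections of $I\times K$. For each shape $s_1$ of $A$ at $I\times K$ with $\pi_*s_1=s$, define

$$\psi^{s_1}_\theta(a')=\psi_{\pi\theta}(a')(\pi'\theta),\qquad\theta:J\to I\times K.$$

This is defined when $\theta_*\operatorname{sh}a'=s_1$, because then $(\pi\theta)_*\operatorname{sh}a'=s$. It is natural in $S$, and

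$$\tau_*\psi^{s_1}_{\theta\tau}(a')=\big(\tau_*\psi_{\pi\theta\tau}(a')\big)(\pi'\theta)=\psi^{s_1}_\theta(\tau_*a').$$

So $\psi^{s_1}$ is a germ over $(I\times K,s_1)$ into $P$.

Let $y:K$ be fresh and put $u_1=(u,y)$. Since $\pi$ is an epimorphism, we can run the computation of Lemma 14(b) at answer type $P$:

$$t=\lambda y.\ \mathsf{extend}_A(\xi,u_1)\,\big(\xi_1\mapsto\mathsf{reify}_P(\psi^{\operatorname{sh}\xi_1},u_1,\xi_1)\big).$$

The shape condition ensures that the continuation is defined on all its arguments.

To check the equation, fix $\sigma\in\mathcal C(J,K)$. Put $b=\sigma(c)$ and $\theta=\langle\rho,\sigma\rangle$. From $\gamma[y\mapsto b]$, the computation reaches some $(\xi_1,\gamma')$ such that $\xi_1$ describes $x$ at $(\gamma',[\![u_1]\!]\gamma')$. Moreover $[\![u_1]\!]\gamma'=\theta(c)$. Let $t_1$ be the value of the continuation at $\xi_1$. The induction hypothesis gives

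$$\operatorname{obs}_c([\![t]\!]\gamma)(\sigma)=\operatorname{obs}_c([\![t_1]\!]\gamma')=\psi^{\operatorname{sh}\xi_1}_\theta(a)=\psi_\rho(a)(\sigma).\qquad∎$$

**End of the proof of Proposition 9.** For a local map $\varphi:A\to B$, take $I=1$ and put

$$t_\varphi=\lambda y.\ \mathsf{reflect}_A(y,*)\,\big(\xi\mapsto\mathsf{reify}_B(\varphi,*,\xi)\big),$$

where $\varphi$ is restricted to a germ over $(1,\operatorname{sh}\xi)$. Lemma 14(a) and Lemma 15, with $\rho$ the unique map to $1$, give equation (2).

By (2), the functions $[\![t_{\psi\varphi}]\!]$ and $[\![t_\psi]\!]\circ[\![t_\varphi]\!]$ have the same observations on every input. By Lemma 13(b) they are equal. In the same way, identities and projections of $\mathcal L$ are interpreted as identities and projections. So $\mathcal L$ satisfies (I3). Lemmas 10 and 12 give the other three conditions. ∎

## 6. Proof of Theorem 1

The implications (a)⇒(b) and (c)⇒(b) are immediate.

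Assume (b). By §2, $|A|=|B|$. By Lemma 7 we may assume that $A,B\in N_d$ for some $d$.

*Proof of (a).* Take an index category for $N_d$. By (I4), the types $A$ and $B$ are isomorphic in it. By (I3), the terms attached to the isomorphism and its inverse are mutually inverse in every model. By set completeness, they are mutually inverse up to βη.

*Proof of (c).* We show by induction on $d$ that types in $N_d$ with equal values are derivably equal. This is clear for $N_0$. If it holds for $N_d$, then derivable equality on $N_{d+1}$ satisfies (A3). It is therefore admissible, and Proposition 8 applies.

*Decidability.* Run two searches in parallel. One looks for a pair of terms with βη-derivations showing that they are inverse. The other looks for positive integers at which the values differ. By the equivalence of (a) and (b), exactly one search succeeds. ∎

## 7. The empty type: proof of Theorem 3

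In every model $[\![W]\!]$ is a singleton. So $W\times A\cong W\times B$ implies equality of values.

For the converse, write $W\cong\sum_{H\subseteq\{1,\dots,n\}}W_H$, where

$$W_H=\prod_{i\in H}\neg\neg X_i\times\prod_{i\notin H}\neg X_i.$$

Fix $H$ and work with terms that have a parameter $w:W_H$. They form a bicartesian closed category, so any type with a map to $0$ is isomorphic to $0$. In particular $X_i\cong0$ for $i\notin H$.

Let $G$ be a $0$-free type in the atoms $X_i$, $i\in H$. By induction on $G$, the type $\neg\neg G$ is inhabited, so $(G\to0)\cong0$. For every type $P$ we also have $0+P\cong P$, $0\times P\cong0$ and $(0\to P)\cong1$. By induction, every type $A$ is therefore isomorphic in this category to a type $A_H$ that is either $0$ or a $0$-free type in those atoms.

These isomorphisms can be interpreted in any model whose nonempty sets are exactly the $S_i$ with $i\in H$. So if $A$ and $B$ have equal values, then $A_H$ and $B_H$ are either both $0$, or both $0$-free with equal values on the positive integers. By Theorem 1, $A_H\cong B_H$.

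Thus $A$ and $B$ are isomorphic with parameter $w$, which gives $W_H\times A\cong W_H\times B$. Summing over $H$ finishes the proof. ∎

## 8. The negative results

### Proof of Theorem 4

Let $X$ be the type variable. Put

$$D=\textstyle\sum_{b:2}(\mathsf{if}\ b\ \mathsf{then}\ X\ \mathsf{else}\ 1),\qquad G(d)=\mathsf{if}\ \pi_1d\ \mathsf{then}\ 2\ \mathsf{else}\ 1.$$

Thus $D$ is $X+1$. Consider the types

$$A=\sum_{f:D\to D}\ \sum_{d:D}G(f\,d),\qquad B=\sum_{f:D\to D}\ \sum_{d:D}G(d).$$

Suppose $D$ has $N$ elements. For any $d,d'$ there are $N^{N-1}$ functions with $f(d)=d'$. So both types have $N^N\sum_d\#G(d)$ elements.

Presheaf categories model this type theory, even with extensional equality [12]. Interpret it in the category whose objects are functions $S_0\to S_1$ and whose morphisms are commuting squares. The global elements of such an object are the elements of $S_0$.

Let $X$ be $\{a,a'\}\to\{*\}$. Then $D$ has three global elements $a,a',e$. Over them $G$ has $2,2,1$ global elements respectively.

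The global elements of $D\to D$ are the endomorphisms of $D$. These are the self-maps of $\{a,a',e\}$ that preserve the equivalence relation with classes $\{a,a'\}$ and $\{e\}$. There are $4+1$ choices for $(f(a),f(a'))$ and $3$ for $f(e)$, so there are $15$ such maps. Hence $B$ has $15\cdot5=75$ global elements.

Among the $45$ pairs $(f,d)$, the condition $f(d)\in\{a,a'\}$ holds $12$ times with $d=a$, $12$ times with $d=a'$, and $10$ times with $d=e$. Hence $A$ has $45+34=79$ global elements.

A definable isomorphism would induce a bijection on global elements, so none exists. ∎

### Proof of Theorem 5

We use two published facts about cellular automata on $\mathbb Z^2$. Injectivity is undecidable (Kari [16]). An injective automaton is bijective, and its inverse is a cellular automaton (Richardson [19]).

Put $2=1+1$ and $R=(X\to X)\times(X\to2)\times(X\to2)$. With $\oplus$ denoting pointwise exclusive or, the map

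$$\alpha(f,p,q)=(f,\ q,\ p\oplus(q\circ f))$$

is definable. It has the definable inverse $(f,p,q)\mapsto(f,\ q\oplus(p\circ f),\ p)$. So $\mathbb Z^2$ acts on $R\times R$ by the definable maps $\alpha^i\times\alpha^j$.

Let $G$ be a cellular automaton with alphabet $Q=1+\dots+1$, neighbourhood $v_1,\dots,v_r$ and local rule $g:Q^r\to Q$. The rule $g$ is definable by cases. Define an endomorphism of the type $R\times R\to Q$ by

$$t_G=\lambda h.\lambda z.\ g\big(h(v_1\cdot z),\dots,h(v_r\cdot z)\big).$$

Write $h_z$ for the configuration $v\mapsto h(v\cdot z)$. In every model, $(t_Gh)_z=G(h_z)$ and $h(z)=h_z(0)$.

Suppose $G$ is injective. Then $t_G$ and $t_{G^{-1}}$ are inverse in every model. By set completeness, they are inverse up to βη.

Conversely, suppose $t_G$ is invertible. Interpret $X$ as $\mathbb Z$. Let $w=(f,0,\delta)$, where $f(x)=x-1$ and $\delta$ is the indicator function of $\{0\}$. By induction on $j\ge0$, the support of the last component of $\alpha^jw$ has maximum $j$. So $w$ has an infinite orbit, and $z=(w,w)$ has a free $\mathbb Z^2$-orbit.

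Any two configurations can therefore be written as $h_z$ and $h'_z$, with $h$ and $h'$ equal outside this orbit. If $G(h_z)=G(h'_z)$, then $t_Gh$ and $t_Gh'$ agree both on the orbit and outside it. Hence $h=h'$, and $G$ is injective.

So $t_G$ is invertible exactly when $G$ is injective, and $t_G$ is computable from $G$. ∎

## References

1. T. Alsulami, M. Jackson, M. Kinyon. Multiplicatively idempotent HSI algebras satisfy all equations of ℕ. arXiv:2609.16922, 2026.
2. T. Altenkirch. Hereditary permutations for simple types revisited: a baby case for University Algebra. arXiv:2611.26507, 2026.
3. T. Altenkirch, P. Dybjer, M. Hofmann, P. Scott. Normalization by evaluation for typed lambda calculus with coproducts. *LICS*, 2001.
4. J. Ax. On Schanuel's conjectures. *Ann. of Math.* 93, 1971.
5. V. Balat, O. Danvy. Memoization in type-directed partial evaluation. *GPCE*, 2002.
6. V. Balat, R. Di Cosmo, M. Fiore. Extensional normalisation and type-directed partial evaluation for typed lambda calculus with sums. *POPL*, 2004.
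7. K. Bruce, R. Di Cosmo, G. Longo. Provable isomorphisms of types. *Math. Structures Comput. Sci.* 2, 1992.
8. M. Dezani-Ciancaglini. Characterization of normal forms possessing inverse in the λβη-calculus. *Theoret. Comput. Sci.* 2, 1976.
9. D. Dougherty, R. Subrahmanyam. Equality between functionals in the presence of coproducts. *Inform. and Comput.* 157, 2000.
10. M. Fiore, R. Di Cosmo, V. Balat. Remarks on isomorphisms in typed lambda calculi with empty and sum types. *LICS*, 2002; *Ann. Pure Appl. Logic* 141, 2006.
11. R. Gurevič. Equational theory of positive numbers with exponentiation is not finitely axiomatizable. *Ann. Pure Appl. Logic* 49, 1990.
12. M. Hofmann. Syntax and semantics of dependent types. In *Semantics and Logics of Computation*, Cambridge University Press, 1997.
13. D. Ilik. Continuation-passing style models complete for intuitionistic logic. arXiv, 2011; *Ann. Pure Appl. Logic* 164, 2013.
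14. D. Ilik. Axioms and decidability for type isomorphism in the presence of sums. *CSL-LICS*, 2014. arXiv:1401.2567.
15. D. Ilik. The exp-log normal form of types. *POPL*, 2017. arXiv:1502.04634.
16. J. Kari. Reversibility and surjectivity problems of cellular automata. *J. Comput. System Sci.* 48, 1994.
17. L. Lovász. Operations with structures. *Acta Math. Acad. Sci. Hungar.* 18, 1967; Direct product in locally finite categories. *Acta Sci. Math. (Szeged)* 33, 1972.
18. A. Macintyre. The laws of exponentiation. In *Model Theory and Arithmetic*, Lecture Notes in Math. 890, 1981.
19. D. Richardson. Tessellations with local transformations. *J. Comput. System Sci.* 6, 1972.
20. G. Scherer. Deciding equivalence with sums and the empty type. *POPL*, 2017. arXiv:1610.01213.
21. S. Soloviev. The category of finite sets and cartesian closed categories. *J. Soviet Math.* 22, 1983.
22. A. J. Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. *J. Amer. Math. Soc.* 9, 1996.
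23. A. J. Wilkie. On exponentiation: a solution to Tarski's high school algebra problem. *Quaderni di Matematica* 6, 2000.
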